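\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{problem}[definition]{Problem}
\newtheorem{note}[definition]{Note}
\newtheorem{proposition}[definition]{Proposition}

\def\F{\mathbb F}
\def\K{\mathbb K}
\def\Z{\mathbb Z}
\def\Sk{\mathcal S}
\def\PP{\mathcal P}
\def\DD{\mathcal D}
\def\OO{\mathcal O}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Askey--Wilson triples and\\ the simplicity of skein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Kauffman bracket skein algebra of a surface of genus at least two, for a parameter $q$ that is not a root of unity. We show that this algebra is simple when the surface is closed. When the surface has boundary, we let each boundary curve act as a scalar and determine exactly which scalars give a simple algebra. In every case we show that there is no nonzero finite-dimensional module. The proof uses the split decomposition obtained from two opposite flags, following the work of Ito and Terwilliger on $q$-inverting pairs.
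\end{abstract}

\section{Introduction}

\noindent We work over an algebraically closed field $\F$ of any characteristic. A nonzero scalar $q^{1/2}\in\F$ is fixed, and its square $q$ is assumed not to be a root of unity.

\medskip
\noindent The skein algebra of a surface was introduced by Przytycki \cite{Pr} and Turaev \cite{Tu}. It quantizes the $SL_2$ character variety of the surface \cite{BFK}. At a root of unity it has a large center and many finite-dimensional modules \cite{BW}, \cite{FKL1}. Away from roots of unity, the skein algebra of a closed surface is a domain with trivial center \cite{PS}. It acts faithfully on the skein module of a handlebody \cite{Le}, and it can be described by difference operators \cite{MP}, \cite{DS}. These facts raise the question of whether it is simple. For the closed torus it is the ring of invariants of a quantum torus under an involution \cite{FG}, and in characteristic zero simplicity then follows from \cite{Mo}. For the one-holed torus and the four-holed sphere, the finite-dimensional irreducible modules are classified in \cite{HP}, \cite{Hu}. We know of no earlier answer in genus two or more.

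\medskip
\noindent In this paper we answer the question for all surfaces of genus at least two. If the surface is closed, then its skein algebra is simple. If it has boundary, then the boundary curves are central and we specialize them to scalars. The resulting algebra is simple if and only if these scalars avoid an explicit list of {\it resonances}.

\medskip
\noindent The method comes from the paper \cite{IT} of Ito and Terwilliger. They consider two linear maps, each of which preserves one flag and moves the other flag by one step. If the two maps act irreducibly, then the flags are opposite, and intersecting them gives a {\it split decomposition} on which both maps are bidiagonal. This argument goes back to \cite{ITT}. We apply it to two curves that meet twice. It lets us choose a pants decomposition adapted to a given ideal, and a resonance can then be read off from that decomposition. The bidiagonal form that we obtain is also a consequence of Huang's classification \cite{Hu}. Our use of weights and walls is modeled on the theory of Gelfand--Tsetlin modules \cite{FO}, \cite{We}.

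\medskip
\noindent The paper is organized as follows. Section 2 recalls the skein algebra, and Section 3 recalls its connection with the Askey--Wilson relations. The main results are Theorems \ref{thm:fd}, \ref{thm:simple}, \ref{thm:ideal} in Section 4. They are proved in Sections 5--9. Section 10 lists some open problems.

\section{The skein algebra}

\noindent In this section we define the algebras of interest and recall their bases. For a nonzero scalar $x$ we write
\[
\br{x}=x+x^{-1}.
\]
Thus $\br x=\br y$ if and only if $y=x^{\pm1}$. We fix a compact connected oriented surface $\Sigma$ of genus $g\geq2$, with boundary components $\partial_1,\ldots,\partial_n$ $(n\geq0)$. By a {\it curve} we mean an isotopy class of simple closed curves that are neither contractible nor parallel to the boundary. A {\it multicurve} is a disjoint union of curves, possibly empty and possibly with parallel components.

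\begin{definition}\rm \cite{Pr}, \cite{Tu}
The {\it skein algebra} $\Sk(\Sigma)$ is spanned over $\F$ by the isotopy classes of framed links in $\Sigma\times[0,1]$, subject to two relations. A crossing equals $q^{1/2}$ times its positive smoothing plus $q^{-1/2}$ times its negative smoothing. A trivial circle equals $-\br q$. The product is given by stacking.
\end{definition}

\begin{definition}\rm \cite{FKL2}
Let $L=(L_1,\ldots,L_n)$ be a sequence of nonzero scalars in $\F$. The {\it sliced skein algebra} $\Sk_L$ is the quotient of $\Sk(\Sigma)$ by the central elements $\partial_i+\br{L_i}$ $(1\leq i\leq n)$. If $n=0$ then $\Sk_L=\Sk(\Sigma)$.
\end{definition}

\begin{proposition}\label{prop:basis}
{\rm \cite{Pr}, \cite{FKL2}}
The multicurves form a basis for $\Sk_L$. The algebra $\Sk_L$ has no zero divisors.
\end{proposition}

\noindent A {\it pants decomposition} $\PP$ is a maximal set of disjoint distinct curves. It has $3g-3+n$ elements and cuts $\Sigma$ into $2g-2+n$ pairs of pants. Each pair of pants has three {\it cuffs}. A cuff is {\it internal} if it is a side of a curve in $\PP$, and {\it external} if it is some $\partial_i$. The {\it dual graph} has the pants as vertices and $\PP$ as edges, and it is connected. We call $\gamma\in\PP$ a {\it loop} if it is a loop in this graph.

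Let $\Lambda$ be the set of $s\in\Z^\PP$ whose sum over the internal cuffs of each pair of pants is even. We recall the Dehn--Thurston coordinates.

\begin{proposition}\label{prop:dt}
{\rm \cite[Section 1.2]{PH}}
The multicurves correspond bijectively to the pairs $(m,w)\in\Lambda\times\Z^\PP$ such that $m_\gamma\geq0$ for all $\gamma$, and $w_\gamma\geq0$ whenever $m_\gamma=0$. Here $m_\gamma$ is the geometric intersection number with $\gamma$. If $m_\gamma>0$, then increasing $w_\gamma$ by $1$ shifts the gluing along $\gamma$ by one strand. If $m_\gamma=0$, then it adds a copy of $\gamma$.
\end{proposition}

\section{Askey--Wilson triples}

\noindent In this section we recall the relations satisfied by the curves in a small subsurface. Fix an algebraically closed field $\K\supseteq\F$ of infinite transcendence degree over $\F$. An element of $\K$ is called {\it constant} if it lies in $\F$.

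\begin{definition}\label{def:aw}\rm (Compare \cite{Zh}, \cite{Te}.)
Let $t\in\F$ be nonzero and not a root of unity, and let $p_1,p_2,p_3,\omega\in\K$. An {\it Askey--Wilson triple} with these parameters consists of linear maps $A,B,C$ on a $\K$-vector space such that
\begin{align}
tAB-t^{-1}BA+(t^2-t^{-2})C&=(t-t^{-1})p_3,\label{eq:aw3}\\
tBC-t^{-1}CB+(t^2-t^{-2})A&=(t-t^{-1})p_1,\label{eq:aw1}\\
tCA-t^{-1}AC+(t^2-t^{-2})B&=(t-t^{-1})p_2,\label{eq:aw2}
\end{align}
and
\begin{equation}\label{eq:cas}
tBCA+t^2A^2+t^2B^2+t^{-2}C^2-tp_1A-tp_2B-t^{-1}p_3C=\br t^2-\omega .
\end{equation}
\end{definition}

\begin{note}\rm
The vector space may have infinite dimension, and $A,B,C$ are not assumed to be diagonalizable.
\end{note}

\noindent The following result of Bullock and Przytycki is restated in our notation.

\begin{theorem}\label{thm:bp}
{\rm \cite{BP}}
Let $Y$ be a four-holed sphere or a one-holed torus, and let $\gamma$ be a curve in $Y$. There are curves $\gamma',\gamma''$ in $Y$ such that $-\gamma,-\gamma',-\gamma''$ act as an Askey--Wilson triple on every $\K\otimes\Sk(Y)$-module on which the boundary components act as scalars. The parameters are as follows.
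\begin{enumerate}
\item[{\rm(i)}] Let $Y$ be a four-holed sphere whose boundary components act as $-\br a$, $-\br b$, $-\br c$, $-\br d$, with $\gamma$ separating the first two from the last two. Then $t=q$,
\begin{align*}
p_1&=\br a\br b+\br c\br d,\\
\omega&=\br a\br b\br c\br d+\br a^2+\br b^2+\br c^2+\br d^2,
\end{align*}
and $p_2,p_3$ are $\br a\br c+\br b\br d$ and $\br a\br d+\br b\br c$ in some order. The curves $\gamma',\gamma''$ meet $\gamma$ twice and differ by a half twist along $\gamma$.
\item[{\rm(ii)}] Let $Y$ be a one-holed torus whose boundary acts as $-\br a$. Then $t=q^{1/2}$, $p_1=p_2=p_3=0$, and $\omega=2-\br a$.
\end{enumerate}
\end{theorem}

\section{Resonance}

\noindent In this section we define resonance and state the main results.

\begin{definition}\label{def:res}\rm
We call $L$ {\it resonant} if at least one of the following holds.
\begin{enumerate}
\item[(R1)] $L_i=\pm q^j$ for some $i$ and some nonzero integer $j$.
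\item[(R2)] $L_1^{\varepsilon_1}\cdots L_n^{\varepsilon_n}=q^{k}$ for some signs $\varepsilon_i=\pm1$ and some integer $k$ such that $k-(2g-2+n)$ is even and nonnegative.
\end{enumerate}
\end{definition}

\begin{note}\label{note:closed}\rm
If $n=0$ then $L$ is not resonant, since $q^k\neq1$ for $k\geq2g-2$.
\end{note}

\begin{theorem}\label{thm:fd}
The algebra $\Sk(\Sigma)$ has no nonzero finite-dimensional module.
\end{theorem}

\begin{theorem}\label{thm:simple}
If $L$ is not resonant, then $\Sk_L$ is simple.
\end{theorem}

\begin{theorem}\label{thm:ideal}
If $L$ is resonant, then $\Sk_L$ is not simple.
\end{theorem}

\begin{corollary}\label{cor:closed}
The skein algebra of a closed oriented surface of genus at least two is simple, over any field and for any $q$ that is not a root of unity.
\end{corollary}
\pf A nonzero proper ideal remains nonzero and proper over the algebraic closure. Now use Theorem \ref{thm:simple} and Note \ref{note:closed}.
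\epf

\begin{remark}\rm
Let a closed surface of genus at least two be a boundary component of a compact oriented $3$-manifold. By Corollary \ref{cor:closed}, the skein module of the manifold is either zero or a faithful module for the skein algebra of the surface. For handlebodies, faithfulness is the theorem of L\^e \cite{Le}.
\end{remark}

\section{Some linear algebra}

\noindent Throughout this section $A,B,C$ is an Askey--Wilson triple on a space $V$. We first construct maps between the eigenspaces of $A$. Define
\begin{align*}
E(y)&=t^{-1}C+ty^{-1}B, & \Xi(z)&=z^2-p_1z+\omega-4,\\
R(y)&=(y-y^{-1})E(y)+y^{-1}p_3-p_2, & \Omega(z)&=(z^2-4)\Xi(z)+p_2^2+p_3^2-p_2p_3z.
\end{align*}

\begin{lemma}\label{lem:raise}
Assume that $Av=\br xv$, and put $y=tx$. Then the following hold.
\begin{enumerate}
\item[{\rm(i)}] $AR(y)v=\br{t^2x}R(y)v$ and $R(y^{-1})R(y)v=\Omega(\br y)v$.
\item[{\rm(ii)}] If $p_2=p_3=0$, then $AE(y)v=\br{t^2x}E(y)v$ and $E(y^{-1})E(y)v=-\Xi(\br y)v$.
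\end{enumerate}
\end{lemma}
\pf By (\ref{eq:aw3}) and (\ref{eq:aw2}),
\begin{align*}
ABv&=t^{-2}\br xBv-t^{-1}(t^2-t^{-2})Cv+t^{-1}(t-t^{-1})p_3v,\\
ACv&=t^2\br xCv+t(t^2-t^{-2})Bv-t(t-t^{-1})p_2v.
\end{align*}
Therefore
\begin{equation}\label{eq:e1}
(A-\br{t^2x})E(y)v=(t-t^{-1})(y^{-1}p_3-p_2)v.
\end{equation}
Next, $E(y^{-1})E(y)=t^2B^2+t^{-2}C^2+yBC+y^{-1}CB$. By (\ref{eq:aw1}),
\[
(yBC+y^{-1}CB)v=tBCAv+x^{-1}\bigl((t^2-t^{-2})\br x-(t-t^{-1})p_1\bigr)v.
\]
Eliminating $BCA$ by (\ref{eq:cas}), we obtain
\begin{equation}\label{eq:e2}
E(y^{-1})E(y)v=\bigl(tp_2B+t^{-1}p_3C-\Xi(\br y)\bigr)v.
\end{equation}
Lines (\ref{eq:e1}), (\ref{eq:e2}) give (ii). The first equation in (i) follows from (\ref{eq:e1}) and $\br{t^2x}-\br x=(t-t^{-1})(y-y^{-1})$. The second follows from (\ref{eq:e2}) and the expansion
\[
R(y^{-1})R(y)=(4-\br y^2)\bigl(E(y^{-1})E(y)-tp_2B-t^{-1}p_3C\bigr)+p_2^2+p_3^2-p_2p_3\br y .
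\]
\epf

\noindent In the situation of Theorem \ref{thm:bp}(i), expanding both sides shows that
\begin{equation}\label{eq:omega}
\Omega(z)=(z-\br{ab})(z-\br{ab^{-1}})(z-\br{cd})(z-\br{cd^{-1}}).
\end{equation}
In the situation of Theorem \ref{thm:bp}(ii) we have
\begin{equation}\label{eq:xi}
\Xi(\br y)=\br{y^2}-\br a.
\end{equation}

\medskip
\noindent We now construct a flag. Put $\beta=\br{t^2}$. Eliminating $C$ from (\ref{eq:aw3})--(\ref{eq:aw2}) gives
\begin{align}
A^2B-\beta ABA+BA^2+(t^2-t^{-2})^2B+(t-t^{-1})^2p_3A&\in\K,\label{eq:c1}\\
B^2A-\beta BAB+AB^2+(t^2-t^{-2})^2A+(t-t^{-1})^2p_3B&\in\K.\label{eq:c2}
\end{align}
By (\ref{eq:aw3}), a subspace invariant under $A,B$ is invariant under $C$.

\begin{lemma}\label{lem:flag}
Assume that $A$ has only finitely many eigenvalues, and that $\br x$ is one of them. Then there exist $x_0\in xt^{2\Z}$ and a nonzero $v\in V$ with the following properties. Put $\theta_i=\br{x_0t^{-2i}}$, $F_{-1}=0$, and $F_i={\rm Span}(v,Bv,\ldots,B^iv)$. Then
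\[
(A-\theta_i)F_i\subseteq F_{i-1},\qquad BF_i\subseteq F_{i+1}\qquad\qquad(i\geq0),
\]
and $\bigcup_iF_i$ has finite dimension. The same statement holds with $A,B$ interchanged.
\end{lemma}
\pf The scalars $\br{xt^{2i}}$ $(i\geq0)$ take infinitely many values. So we can choose $x_0$ such that $\theta_0$ is an eigenvalue of $A$ and $\theta_{-1}$ is not. Let $v$ be an eigenvector for $\theta_0$. Applying (\ref{eq:c1}) to $v$ gives $(A-\theta_{-1})(A-\theta_1)Bv\in\K v$. The map $A-\theta_{-1}$ is injective and sends $\K v$ onto itself, so $(A-\theta_1)Bv\in F_0$. For $i\geq1$, apply (\ref{eq:c2}) to $B^{i-1}v$. By induction on $i$,
\[
AB^{i+1}v\equiv(\beta\theta_i-\theta_{i-1})B^{i+1}v=\theta_{i+1}B^{i+1}v \pmod{F_i}.
\]
This proves the inclusions. If the $F_i$ were all distinct, then every $\theta_i$ $(i\geq 0)$ would be an eigenvalue of $A$, which is impossible. So $F_i=F_{i+1}$ for some $i$, and the sequence is constant from there on. The last assertion holds because (\ref{eq:c1}), (\ref{eq:c2}) are symmetric in $A,B$.
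\epf

\noindent The proof of the next lemma is the argument of \cite[Section 8]{IT}.

\begin{lemma}\label{lem:split}
Assume that $V$ has finite dimension $\ell+1$ and is irreducible under $A,B,C$. Then $V$ has a basis $u_0,\ldots,u_\ell$ such that
\[
Au_i=\theta_iu_i+\varphi_iu_{i-1},\qquad Bu_i=\theta^*_{\ell-i}u_i+u_{i+1}\qquad(0\leq i\leq\ell).
\]
Here $u_{-1}=u_{\ell+1}=0$, and $\theta_i,\theta_i^*,\varphi_i$ are scalars with $\varphi_1,\ldots,\varphi_\ell$ nonzero.
\end{lemma}
\pf Let $F_i,\theta_i$ be as in Lemma \ref{lem:flag}, and let $G_i,\theta_i^*$ be the corresponding objects with $A,B$ interchanged. By irreducibility both flags reach $V$, so $\dim F_i=\dim G_i=i+1$ for $0\leq i\leq\ell$. We have
\begin{align*}
(A-\theta_i)(F_i\cap G_j)&\subseteq F_{i-1}\cap G_{j+1},\\
(B-\theta^*_j)(F_i\cap G_j)&\subseteq F_{i+1}\cap G_{j-1}.
\end{align*}
Hence $\sum_{i+j=\ell-1}F_i\cap G_j$ is invariant. It lies in $F_{\ell-1}$, so it is zero. The space $U_i=F_i\cap G_{\ell-i}$ is nonzero by counting dimensions, and we have just seen that it meets $F_{i-1}$ in zero. So each $U_i$ is a line, and $V$ is their direct sum. The map $A-\theta_i$ sends $U_i$ into $U_{i-1}$. It is nonzero on $U_i$ for $i>0$, since otherwise $U_i+\cdots+U_\ell$ would be invariant. Similarly $B-\theta^*_{\ell-i}$ sends $U_i$ onto $U_{i+1}$ for $i<\ell$. The result follows.
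\epf

\begin{proposition}\label{prop:rigid}
Assume that $V$ is finite-dimensional and irreducible, and that all the eigenvalues of $A,B,C$ are constant. Then $p_1,p_2,p_3,\omega$ are constant. In the situation of Theorem \ref{thm:bp}(i), the scalars $a,b,c,d$ are constant.
\end{proposition}
\pf We use the basis from Lemma \ref{lem:split}, with $\varphi_0=\varphi_{\ell+1}=0$. The $\theta_i,\theta_i^*$ are constant. For $1\leq i\leq\ell$, apply (\ref{eq:c1}) to $u_i$, take the coefficient of $u_{i-1}$, and divide by $\varphi_i$. This gives
\[
\varphi_{i-1}-\beta\varphi_i+\varphi_{i+1}+(t-t^{-1})^2p_3\in\F .
\]
The matrix of this linear system for $\varphi_1,\ldots,\varphi_\ell$ has determinant
\[
\pm\frac{t^{2\ell+2}-t^{-2\ell-2}}{t^2-t^{-2}}\neq0.
\]
So $\varphi_i\in\psi_ip_3+\F$ for some $\psi_i\in\F$, where $\psi_0=\psi_{\ell+1}=0$.

Suppose that $p_3$ is not constant, so that it is transcendental over $\F$. By (\ref{eq:aw3}) the matrix of $C$ is tridiagonal. Its subdiagonal entries are constant, and its other entries lie in $\F p_3+\F$. The coefficient of $p_3$ in the $i$th diagonal entry is
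\[
c_i=\frac{t-t^{-1}-t\psi_{i+1}+t^{-1}\psi_i}{t^2-t^{-2}}.
\]
If $c_0,\ldots,c_\ell$ were all zero, then $\psi_i=1-t^{-2i}$ for $0\leq i\leq\ell+1$, contradicting $\psi_{\ell+1}=0$. Now view $\det(\xi-C)$ as a polynomial over $\F$ in $\xi$ and $p_3$. Its homogeneous part of top degree is $\prod_i(\xi-c_ip_3)$, which involves $p_3$. This is impossible, since the eigenvalues of $C$ are constant.

So $p_3$ is constant. Then the matrices of $A,B,C$ have constant entries, and $p_1,p_2,\omega$ are constant by (\ref{eq:aw1})--(\ref{eq:cas}). Consequently the roots of $\Omega$ are constant. By (\ref{eq:omega}) so are $ab^{\pm1}$ and $cd^{\pm1}$, and hence so are $a,b,c,d$.
\epf

\section{Weights and walls}

\noindent In this section we study the common eigenvalues of disjoint curves. From now on a {\it module} means a $\K\otimes\Sk_L$-module. Fix a proper two-sided ideal $I$ of $\Sk_L$.

\begin{definition}\rm
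Let $\DD$ be a set of disjoint distinct curves. A {\it labeling} of $\DD$ assigns to each $\gamma\in\DD$ a nonzero {\it label} $X_\gamma\in\K$. We always give $\partial_i$ the label $L_i$. A vector $v$ in a module {\it has weight $X$} if $\gamma v=-\br{X_\gamma}v$ for all $\gamma\in\DD$. We call $X$ an {\it $I$-weight} if some module annihilated by $I$ contains a nonzero vector of weight $X$.
\end{definition}

\noindent Inverting a label does not change these notions. The labeling of the empty set is an $I$-weight.

\begin{lemma}\label{lem:ext}
Let $X$ be an $I$-weight on $\DD$, and let $\F(X)$ be the field generated by its labels. Let $\gamma\notin\DD$ be a curve disjoint from the curves in $\DD$. Then one of the following holds.
\begin{enumerate}
\item[{\rm(i)}] Giving $\gamma$ any label transcendental over $\F(X)$ produces an $I$-weight.
\item[{\rm(ii)}] There is a nonzero polynomial $f$ over $\F(X)$ such that $f(\gamma)$ kills every vector of weight $X$ in every module annihilated by $I$.
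\end{enumerate}
In either case $X$ extends to an $I$-weight on $\DD\cup\{\gamma\}$.
\end{lemma}
\pf Let $J$ be the left ideal of $Q=\F(X)\otimes(\Sk_L/I)$ generated by the elements $\delta+\br{X_\delta}$ $(\delta\in\DD)$. If $J$ contains a nonzero polynomial in $\gamma$, then (ii) holds. In that case $\gamma$ has an eigenvector in each nonzero space of weight $X$. Otherwise, note that $J\gamma\subseteq J$, so $Q/J$ is a right $\F(X)[\gamma]$-module in which $1$ is not a torsion element. Let $x$ be transcendental over $\F(X)$, and embed $\F(X)[\gamma]$ in $\K$ by $\gamma\mapsto-\br x$. Then $1\otimes1$ is a nonzero vector of $(Q/J)\otimes_{\F(X)[\gamma]}\K$ with the weight required in (i).
\epf

\noindent In case (ii) we say that $\gamma$ is {\it bound} over $X$. It then has only finitely many possible labels, all algebraic over $\F(X)$. Given an $I$-weight on a pants decomposition $\PP$, we call $\gamma\in\PP$ {\it bound} if it is bound over the restriction to $\PP\setminus\{\gamma\}$.

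\begin{lemma}\label{lem:step}
Let $v$ be a nonzero vector of weight $X$ on a pants decomposition $\PP$. Let $\gamma\in\PP$ and $x\in\{X_\gamma,X_\gamma^{-1}\}$.
\begin{enumerate}
\item[{\rm(i)}] Assume that $\gamma$ is not a loop. Let $a,b$ and $c,d$ be the labels of the other cuffs of the two adjacent pants. If $qx$ is not of the form $a^{\pm1}b^{\pm1}$ or $c^{\pm1}d^{\pm1}$, then $v$ generates a nonzero vector whose weight gives $\gamma$ the label $q^2x$ and agrees with $X$ elsewhere.
\item[{\rm(ii)}] Assume that $\gamma$ is a loop. Let $a$ be the label of the third cuff of the adjacent pants. If $qx^2\neq a^{\pm1}$, then the same holds with the label $qx$.
\end{enumerate}
\end{lemma}
\pf Gluing the adjacent pants along $\gamma$ gives a four-holed sphere or a one-holed torus $Y$. The curves in $Y$ commute with those in $\PP\setminus\{\gamma\}$, so they act on each common eigenspace of the latter. Apply Theorem \ref{thm:bp}, Lemma \ref{lem:raise}, and (\ref{eq:omega}), (\ref{eq:xi}).
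\epf

\begin{definition}\rm
Let $X$ be a labeling of $\PP$, and let $P$ be a pair of pants whose cuffs have labels $a,b,c$. A {\it wall} of $P$ is a choice of signs $\varepsilon_1,\varepsilon_2,\varepsilon_3$ on its cuffs such that $a^{\varepsilon_1}b^{\varepsilon_2}c^{\varepsilon_3}=q^k$ for a positive odd integer $k$.
\end{definition}

\begin{lemma}\label{lem:wall}
Let $X$ be an $I$-weight on $\PP$, and let $\gamma\in\PP$ be bound.
\begin{enumerate}
\item[{\rm(i)}] If $\gamma$ is not a loop, then among the walls of the two adjacent pants there is one with sign $-1$ at $\gamma$ and one with sign $+1$ at $\gamma$.
\item[{\rm(ii)}] If $\gamma$ is a loop, then all the cuffs of the adjacent pants have constant labels.
\end{enumerate}
\end{lemma}
\pf The step in Lemma \ref{lem:step} can be repeated only finitely many times, starting from either $X_\gamma$ or $X_\gamma^{-1}$.

(i) For some $i,j\geq0$, each of $q^{2i+1}X_\gamma$ and $q^{2j+1}X_\gamma^{-1}$ has the form $a^{\pm1}b^{\pm1}$ or $c^{\pm1}d^{\pm1}$. These equations are the required walls.

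(ii) For some $i,j\geq0$ we have $q^{2i+1}X_\gamma^2=a^{\pm1}$ and $q^{2j+1}X_\gamma^{-2}=a^{\pm1}$. The product of the left sides is $q^{2(i+j+1)}\neq1$, so it equals $a^{\pm2}$. Hence $a$ is constant, and then so is $X_\gamma$.
\epf

\section{The induced modules}

\noindent In this section we fix a pants decomposition $\PP$ and describe the module generated freely by a weight vector. The description is a form of the difference operator picture in \cite{MP}, \cite{DS}.

Let $\Gamma\subseteq\Sk_L$ be the polynomial algebra generated by $\PP$. Let $\OO$ be obtained from the Laurent polynomial ring $\F[Z_\gamma^{\pm1}\,|\,\gamma\in\PP]$ by inverting all $Z_\gamma^2-q^k$ $(k\in\Z)$. We map $\Gamma$ to $\OO$ by $\gamma\mapsto-\br{Z_\gamma}$, and put $M=\Sk_L\otimes_\Gamma\OO$. For $s\in\Z^\PP$ write $|s|=\sum_\gamma|s_\gamma|$. The {\it parity} of a multicurve is the class of its intersection vector $m$ modulo $2$. Smoothing a crossing preserves intersection numbers modulo $2$, so parity defines a grading of $\Sk_L$.

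\begin{proposition}\label{prop:ind}
The following hold.
\begin{enumerate}
\item[{\rm(i)}] $\Sk_L$ is a free right $\Gamma$-module.
\item[{\rm(ii)}] $M$ has an $\OO$-basis $\{v_s\}_{s\in\Lambda}$ such that $v_0=1\otimes1$ and $\gamma v_s=-\br{q^{s_\gamma}Z_\gamma}v_s$ for $\gamma\in\PP$.
\item[{\rm(iii)}] If a multicurve $u$ has intersection vector $m$, then $uv_0$ is a combination of the $v_s$ with $|s|\leq|m|$ and $s\equiv m\pmod2$.
\item[{\rm(iv)}] If $\gamma\in\PP$ is not a loop and $\gamma',\gamma''$ are as in Theorem \ref{thm:bp}(i), then $v_0,\gamma'v_0,\gamma''v_0$ are part of an $\OO$-basis.
\end{enumerate}
\end{proposition}
\pf Let $u$ be a multicurve that meets $\gamma\in\PP$ minimally, in $k>0$ points. Resolve the $k$ crossings in $\gamma u$ or $u\gamma$. The two states in which all smoothings have the same sign change the coordinate $w_\gamma$ by $\pm1$. Write $\tau^{\pm1}u$ for these multicurves. Every other state contains a turnback, so it meets $\gamma$ in fewer than $k$ points, and it has no more intersections than $u$ with the other curves of $\PP$. Modulo such terms,
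\begin{equation}\label{eq:top}
\gamma u\equiv(q^{k/2}\tau+q^{-k/2}\tau^{-1})u,\qquad u\gamma\equiv(q^{-k/2}\tau+q^{k/2}\tau^{-1})u .
\end{equation}

Order the intersection vectors $m$ of a given parity by $|m|$, breaking ties arbitrarily. This gives a filtration by $\Gamma$-bimodules. By Proposition \ref{prop:dt}, the quotient indexed by $m$ is a tensor product over $\gamma\in\PP$. The factor at $\gamma$ is $\F[\gamma]$ if $m_\gamma=0$. If $m_\gamma=k>0$, it is $\F[\tau^{\pm1}]$ with the actions (\ref{eq:top}). The latter is a free right $\F[\gamma]$-module with basis $\tau^j,\tau^{j+1}$, for any $j$. This proves (i) and (iv).

After tensoring with $\OO$, the factor $\F[\tau^{\pm1}]$ splits into two free modules of rank one, on which $q^{-k/2}\tau=-Z_\gamma^{\pm1}$. On these the left action of $\gamma$ is $-\br{q^{\pm k}Z_\gamma}$. So the quotient indexed by $m$ contributes one module of rank one for each $s$ with $|s_\gamma|=m_\gamma$ for all $\gamma$. For $i\neq j$ the difference $\br{q^iZ_\gamma}-\br{q^jZ_\gamma}$ is a unit of $\OO$. The filtration therefore splits by the Chinese remainder theorem, and (ii), (iii) follow.
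\epf

\noindent Call a labeling $X$ of $\PP$ {\it regular} if no $X_\gamma^2$ is an integer power of $q$. For regular $X$, the substitution $Z=X$ gives a module $M(X)=\Sk_L\otimes_\Gamma\K$ with basis $\{v_s\}$. The vector $v_s$ has weight $q^sX=(q^{s_\gamma}X_\gamma)_{\gamma\in\PP}$, and distinct $s$ give distinct characters of $\Gamma$. Hence every submodule is spanned by some of the $v_s$. For any vector $v$ of weight $X$ in any module, there is a homomorphism from $M(X)$ that sends $v_0$ to $v$.

\begin{proposition}\label{prop:generic}
Let $I$ be a nonzero proper ideal of $\Sk_L$. Then the labels of any $I$-weight on $\PP$ are algebraically dependent over $\F$.
\end{proposition}
\pf Let $X$ have algebraically independent labels. It suffices to show that $N=IM(X)$ contains $v_0$. By Proposition \ref{prop:ind}(i), the map $u\mapsto uv_0$ is injective on $\Sk_L$. So $N\neq0$, and $N$ contains some $v_s$. The hypotheses of Lemma \ref{lem:step} hold at every weight of $M(X)$. Therefore $N$ contains all $v_{s'}$ with $s'\equiv s\pmod2$.

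Choose a multicurve $u$ of the same parity as $s$. Then $uv_0\in N$, so $u^2v_0\in N$. Since $u^2$ is a multicurve of even parity, $u^2v_0$ is a nonzero combination of vectors $v_{s'}$ with $s'\in2\Z^\PP$. Using Lemma \ref{lem:step} again, we find that $v_0\in N$.
\epf

\section{From nonresonance to simplicity}

\noindent In this section we prove Theorems \ref{thm:fd} and \ref{thm:simple}. The first proposition holds for every $L$.

\begin{proposition}\label{prop:alg}
Let $I$ be a proper ideal of $\Sk_L$. Then some curve is not bound over the empty weight.
\end{proposition}
\pf Suppose that every curve is bound over the empty weight. Then each curve $\gamma$ has a finite nonempty set of labels occurring in $I$-weights. These labels are constant, and the set is closed under inversion. Choose a group homomorphism $\lambda:\F^\times\to\mathbb Q$ with $\lambda(q)=1$. Let $h(\gamma)\geq0$ be the largest value of $\lambda$ on the labels of $\gamma$.

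Let $T\subseteq\Sigma$ be a one-holed torus. Its boundary $\sigma$ is a curve because $g\geq2$. We claim that every curve $\gamma$ of $T$ satisfies
\begin{equation}\label{eq:h}
h(\sigma)=2h(\gamma)+1 .
\end{equation}
Take a pants decomposition containing $\gamma$ and $\sigma$. By Lemma \ref{lem:ext} it has an $I$-weight $X$ with $\lambda(X_\gamma)=h(\gamma)$. Since $qX_\gamma$ is not a label of $\gamma$, Lemma \ref{lem:step}(ii) gives $qX_\gamma^2=X_\sigma^{\pm1}$. So $h(\sigma)\geq2h(\gamma)+1$. Next take an $I$-weight with $\lambda(X_\sigma)=h(\sigma)$ and $\lambda(X_\gamma)\geq0$. Repeating the step in Lemma \ref{lem:step}(ii), we reach a label $x$ of $\gamma$ with $\lambda(x)\geq0$ and $qx^2=X_\sigma^{\pm1}$. So $h(\sigma)=2\lambda(x)+1\leq2h(\gamma)+1$. This proves (\ref{eq:h}).

Two curves that meet once lie in a common one-holed torus, so by (\ref{eq:h}) they have the same value of $h$. Fix $T,\sigma,\gamma$ as above. The complement of $T$ has positive genus. So it contains a pair of pants with cuffs $\sigma,\delta_1,\delta_2$, where each $\delta_i$ is nonseparating in that complement. (The curves $\delta_1,\delta_2$ may coincide.) For each $i$ some curve meets both $\gamma$ and $\delta_i$ exactly once, so $h(\delta_i)=h(\gamma)$.

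Now take a pants decomposition containing $\gamma,\sigma,\delta_1,\delta_2$ and an $I$-weight with $\lambda(X_\sigma)=h(\sigma)$. Since $q^2X_\sigma$ is not a label of $\sigma$, Lemma \ref{lem:step}(i) shows that $qX_\sigma$ has the form $X_\gamma^{\pm1}X_\gamma^{\pm1}$ or $X_{\delta_1}^{\pm1}X_{\delta_2}^{\pm1}$. Applying $\lambda$ gives $h(\sigma)+1\leq2h(\gamma)$, which contradicts (\ref{eq:h}).
\epf

\noindent{\it Proof of Theorem \ref{thm:fd}:}
Suppose that $\Sk(\Sigma)$ has a finite-dimensional irreducible representation. The $\partial_i$ act as scalars, so the representation factors through some $\Sk_L$. Let $I$ be its kernel in $\Sk_L$. Every curve is algebraic over $\F$ modulo $I$, contrary to Proposition \ref{prop:alg}.
\epf

\noindent{\it Proof of Theorem \ref{thm:simple}:}
Let $I$ be a nonzero proper ideal of $\Sk_L$. We assume that (R1) fails, and show that (R2) holds.

Consider all $I$-weights on all pants decompositions. Let $r$ be the largest transcendence degree of $\F(X)$ over $\F$ among them. We have $r>0$ by Proposition \ref{prop:alg} and Lemma \ref{lem:ext}. We have $r<3g-3+n$ by Proposition \ref{prop:generic}. Among the $I$-weights of transcendence degree $r$, choose one with as few constant labels as possible. Call it $X$, and let $\PP$ be its pants decomposition. By Lemma \ref{lem:ext} and the maximality of $r$, a curve $\gamma\in\PP$ is bound if and only if $X_\gamma$ is algebraic over the field generated by the other labels. The rest of the proof is divided into three claims.

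\medskip
\noindent{\it Claim 1. No curve of $\PP$ has a constant label.}

\noindent Suppose otherwise. Since $r>0$ and the dual graph is connected, some pair of pants has an internal cuff $\gamma$ with constant label and another cuff with nonconstant label. The curve $\gamma$ is bound, and it is not a loop by Lemma \ref{lem:wall}(ii).

Take a module annihilated by $I$ that contains a nonzero vector of weight $X$. Let $N$ be the space of vectors whose weight agrees with $X$ on $\PP\setminus\{\gamma\}$. By Theorem \ref{thm:bp}(i), the elements $-\gamma,-\gamma',-\gamma''$ act on $N$ as an Askey--Wilson triple $A,B,C$. Since $\gamma$ is bound, $A$ has finitely many eigenvalues. Apply Lemma \ref{lem:flag} with $x=X_\gamma$, and pass to a minimal nonzero invariant subspace of $\bigcup_iF_i$. We obtain a finite-dimensional irreducible subspace on which the eigenvalues of $A$ are constant. One of $a,b,c,d$ is not constant. So by Proposition \ref{prop:rigid}, $B$ or $C$ has a nonconstant eigenvalue.

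Replace $\gamma$ by the corresponding curve $\gamma'$ or $\gamma''$. This gives an $I$-weight on a new pants decomposition. It has transcendence degree $r$, because the unchanged labels already do. It has fewer constant labels than $X$, a contradiction.

\medskip
\noindent{\it Claim 2. Two walls of the same pair of pants have the same sign at each internal cuff.}

\noindent Let the two walls have values $q^k$ and $q^{k'}$, and multiply or divide their equations. They cannot differ at all three cuffs, since $q^{k+k'}\neq1$. Suppose that they differ at exactly two. Then the label $c$ of the third cuff satisfies $c^{\pm2}=q^{k+k'}$. That cuff is external by Claim 1, and so (R1) holds, contrary to assumption. If they differ at exactly one cuff, then its label $c$ satisfies $c^{\pm2}=q^{k-k'}$, so that cuff is external by Claim 1.

\medskip
\noindent{\it Claim 3. Every pair of pants has a wall. Each curve of $\PP$ receives opposite signs from its two sides.}

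\noindent Let $\gamma\in\PP$ be bound. It is not a loop, by Lemma \ref{lem:wall}(ii) and Claim 1. By Claim 2, the two walls in Lemma \ref{lem:wall}(i) belong to different pants. So both adjacent pants have walls, with opposite signs at $\gamma$.

Conversely, let $P$ be a pair of pants with a wall. The equation of the wall shows that each internal cuff of $P$ is bound, unless that cuff is a loop whose two signs cancel. In the latter case the third cuff has label $q^{\pm k}$, so it is external by Claim 1. Then $\Sigma$ would be a one-holed torus, which it is not.

Since $r<|\PP|$, at least one curve of $\PP$ is bound. The claim now follows because the dual graph is connected.

\medskip
\noindent Choose one wall for each pair of pants, and multiply their equations. By Claim 3 the labels of the curves in $\PP$ cancel. We obtain $L_1^{\pm1}\cdots L_n^{\pm1}=q^k$, where $k$ is a sum of $2g-2+n$ positive odd integers. This is (R2).
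\epf

\section{From resonance to ideals}

\noindent In this section we prove Theorem \ref{thm:ideal}. We may assume that $n\geq1$. Fix a pants decomposition $\PP$ whose dual graph has no loops and no bridges. To obtain one, start with such a decomposition of the closed surface of genus $g$, and insert the pants containing the $\partial_i$ along one edge. Each pair of pants then has at least two internal cuffs, and distinct pants have distinct sets of internal cuffs.

For regular $X$, the sum of the submodules of $M(X)$ that do not contain $v_0$ is the unique maximal submodule. Let $V(X)$ be the irreducible quotient. Its {\it support} is the set of $s$ such that $v_s$ is nonzero in $V(X)$.

\begin{lemma}\label{lem:barrier}
Let $X$ be regular, and let a pair of pants $P$ have a wall with value $q^k$. Put $\phi(s)=\sum\varepsilon_\gamma s_\gamma$, where the sum is over the internal cuffs of $P$ and the $\varepsilon_\gamma$ are the signs of the wall. If $P$ has an external cuff whose label, raised to its sign, equals $\pm q^j$ with $j$ a nonzero integer, assume that $k<2j$. Then $k+\phi(s)>0$ for all $s\in2\Z^\PP$ in the support of $V(X)$.
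\end{lemma}
\pf The equation of the wall defines an irreducible hypersurface $H$ over $\F$ in the space of labelings. The vector $v_s$ vanishes in $V(X)$ if and only if, for every $u\in\Sk_L$, the coefficient of $v_0$ in $uv_s$ vanishes at $X$. These coefficients lie in $\OO$. So it suffices to treat a generic point $X$ of $H$. Such a point is regular, since $P$ has at least two internal cuffs.

By a {\it step} we mean a change of one coordinate of $s\in2\Z^\PP$ by $\pm2$. A monomial in the labels $X_\gamma$ is constant only if its exponent vector is a multiple of that of $\phi$. So the hypothesis of Lemma \ref{lem:step}(i) can fail only for a step at a cuff of $P$. It fails exactly when the value of $k+\phi$ at the midpoint of the step is $0$, or is $2j$ with $j$ as in the statement. Every other step leads from the support into the support.

Suppose that the support contains some $s\in2\Z^\PP$ with $k+\phi(s)<0$. The set of all such $s$ is connected by steps that stay inside it, so it lies in the support. Also, starting from $0$ and decreasing $\phi$, we reach a point $s_1$ of the support with $k+\phi(s_1)=1$. One more step, at some $\gamma$, leads to a point $s_2$ with $k+\phi(s_2)=-1$, which is also in the support.

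Let $R(y)$ be the operator from Lemma \ref{lem:raise} for this step. We have $y^2\neq1$ because $X$ is regular. By Proposition \ref{prop:ind}(iv), $R(y)v_0$ is nonzero in $M(q^{s_1}X)$, so it spans the space of weight $q^{s_2}X$. The homomorphism $M(q^{s_1}X)\to V(X)$ that sends $v_0$ to $v_{s_1}$ is surjective. Therefore $R(y)v_{s_1}$ is a nonzero multiple of $v_{s_2}$ in $V(X)$. In the same way $R(y^{-1})v_{s_2}\neq0$. But $R(y^{-1})R(y)v_{s_1}=\Omega(\br y)v_{s_1}$, and $\Omega(\br y)=0$ by (\ref{eq:omega}). This is a contradiction.
\epf

\noindent{\it Proof of Theorem \ref{thm:ideal}:}
We first find a regular $X$ and a wall whose function $\phi$ is bounded on the part of the support of $V(X)$ in $2\Z^\PP$.

Assume (R1). Inverting $L_i$ if necessary, we have $L_i=\pm q^j$ with $j>0$. Let $\gamma,\delta,\partial_i$ be the cuffs of the pants containing $\partial_i$. Choose a regular $X$ with $X_\gamma X_\delta L_i=q$. Then $X_\gamma^{-1}X_\delta^{-1}L_i=q^{2j-1}$. Lemma \ref{lem:barrier} applies to both of these walls, and gives $-1<s_\gamma+s_\delta<2j-1$.

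Now assume that (R1) fails and (R2) holds. Write $k=\sum_Pk_P$, with one positive odd integer for each pair of pants. Give each $\partial_i$ the sign $\varepsilon_i$, and give the two sides of each curve in $\PP$ opposite signs. Consider the equations stating that these signs form a wall of value $q^{k_P}$ at each $P$. Their product is (R2) and the dual graph is connected, so they have a solution. Any solution may be multiplied by an arbitrary scalar along a cycle of the dual graph, with exponents $\pm1$ given by the orientation. Every edge lies on a cycle, so there is a solution $X$ with no constant label. This $X$ is regular. Lemma \ref{lem:barrier} gives $\phi_P(s)>-k_P$ for all $P$. Since $\sum_P\phi_P=0$, each $\phi_P$ is bounded as required.

It remains to find a nonzero element of $\Sk_L$ that annihilates $V=V(X)$. For a parity $\pi$, let $V^\pi$ be the span of the $v_s$ with $s\equiv\pi$, and choose a multicurve $u_\pi$ of parity $\pi$. Apply Proposition \ref{prop:ind}(iii) to $M(q^sX)$. It shows that for $s\equiv\pi$, the vector $u_\pi v_s$ is a combination of vectors $v_{s'}$ with $s'\in2\Z^\PP$ and $|s'-s|$ bounded independently of $s$. So there is an integer $K$ such that $u_\pi v_s=0$ in $V$ whenever $s\equiv\pi$ and $|\phi(s)|>K$.

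On the weights $q^sX$ with $|\phi(s)|\leq K$, the monomial $\prod Z_\gamma^{\varepsilon_\gamma}$ attached to $\phi$ takes finitely many values, all constant. So some nonzero Laurent polynomial over $\F$ vanishes on these weights. The product of its images under all the inversions $Z_\gamma\mapsto Z_\gamma^{-1}$ is a nonzero element $f\in\Gamma$. Now $u_\pi^2f$ annihilates $V^\pi$ and preserves every $V^{\pi'}$. The product of the elements $u_\pi^2f$ over all $\pi$ therefore annihilates $V$, and it is nonzero by Proposition \ref{prop:basis}. Hence the annihilator of $V$ is a nonzero proper ideal of $\Sk_L$.
\epf

\section{Directions for further research}

\noindent We close with some questions that our results leave open. The hypothesis $g\geq2$ cannot be removed from Theorem \ref{thm:fd}, in view of \cite{HP}, \cite{Hu}.

\begin{problem}\rm
Find the analog of Theorems \ref{thm:simple} and \ref{thm:ideal} in genus zero and one. Classify the finite-dimensional irreducible modules in those cases.
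\end{problem}

\begin{problem}\rm
For resonant $L$, describe all the prime ideals of $\Sk_L$.
\end{problem}

\begin{problem}\rm
For nonresonant $L$, decide whether every nonzero $\Sk_L$-module has Gelfand--Kirillov dimension at least $3g-3+n$.
\end{problem}

\begin{problem}\rm
Extend Corollary \ref{cor:closed} to the skein algebras associated with $SL_N$.
\end{problem}

\begin{thebibliography}{99}

\bibitem{BW} F.~Bonahon and H.~Wong. Representations of the Kauffman bracket skein algebra I: invariants and miraculous cancellations. {\em Invent. Math.} 204 (2016).

\bibitem{BFK} D.~Bullock, C.~Frohman, and J.~Kania-Bartoszy\'nska. Understanding the Kauffman bracket skein module. {\em J. Knot Theory Ramifications} 8 (1999).

\bibitem{BP} D.~Bullock and J.~H.~Przytycki. Multiplicative structure of Kauffman bracket skein module quantizations. {\em Proc. Amer. Math. Soc.} 128 (2000).

\bibitem{DS} R.~Detcherry and R.~Santharoubane. An embedding of skein algebras of surfaces into localized quantum tori from Dehn--Thurston coordinates. {\em Geom. Topol.} 29 (2025).

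\bibitem{FG} C.~Frohman and R.~Gelca. Skein modules and the noncommutative torus. {\em Trans. Amer. Math. Soc.} 352 (2000).

\bibitem{FKL1} C.~Frohman, J.~Kania-Bartoszy\'nska, and T.~L\^e. Unicity for representations of the Kauffman bracket skein algebra. {\em Invent. Math.} 215 (2019).

\bibitem{FKL2} C.~Frohman, J.~Kania-Bartoszy\'nska, and T.~L\^e. Sliced skein algebras and geometric Kauffman bracket. arXiv:2310.06189.

\bibitem{FO} V.~Futorny and S.~Ovsienko. Fibers of characters in Gelfand--Tsetlin categories. {\em Trans. Amer. Math. Soc.} 366 (2014).

\bibitem{HP} M.~Havl\'{\i}\v{c}ek and S.~Po\v{s}ta. On the classification of irreducible finite-dimensional representations of $U'_q({\rm so}_3)$ algebra. {\em J. Math. Phys.} 42 (2001).

\bibitem{Hu} H.-W.~Huang. Finite-dimensional irreducible modules of the universal Askey--Wilson algebra. {\em Comm. Math. Phys.} 340 (2015).

\bibitem{ITT} T.~Ito, K.~Tanabe, and P.~Terwilliger. Some algebra related to $P$- and $Q$-polynomial association schemes. In {\em Codes and Association Schemes}, Amer. Math. Soc., 2001.

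\bibitem{IT} T.~Ito and P.~Terwilliger. $q$-Inverting pairs of linear transformations and the $q$-tetrahedron algebra. {\em Linear Algebra Appl.} 426 (2007).

\bibitem{Le} T.~T.~Q.~L\^e. Faithfulness of geometric action of skein algebras. arXiv preprint.

\bibitem{MP} J.~March\'e and T.~Paul. Toeplitz operators in TQFT via skein theory. {\em Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{Mo} S.~Montgomery. {\em Fixed Rings of Finite Automorphism Groups of Associative Rings}. Lecture Notes in Math. 818, Springer, 1980.

\bibitem{PH} R.~C.~Penner and J.~L.~Harer. {\em Combinatorics of Train Tracks}. Ann. of Math. Studies 125, Princeton Univ. Press, 1992.

\bibitem{Pr} J.~H.~Przytycki. Skein modules of 3-manifolds. {\em Bull. Polish Acad. Sci. Math.} 39 (1991).

\bibitem{PS} J.~H.~Przytycki and A.~S.~Sikora. Skein algebras of surfaces. {\em Trans. Amer. Math. Soc.} 371 (2019).

\bibitem{Te} P.~Terwilliger. The universal Askey--Wilson algebra. {\em SIGMA} 7 (2011), 069.

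\bibitem{Tu} V.~G.~Turaev. Skein quantization of Poisson algebras of loops on surfaces. {\em Ann. Sci. \'Ecole Norm. Sup.} 24 (1991).

\bibitem{We} B.~Webster. Gelfand--Tsetlin modules in the Coulomb context. arXiv:1904.05415.

\bibitem{Zh} A.~S.~Zhedanov. ``Hidden symmetry'' of Askey--Wilson polynomials. {\em Theoret. and Math. Phys.} 89 (1991).

\end{thebibliography}

\end{document}
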